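\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\title[Symmetry of partially decaying solutions]{On the Symmetry of Partially Decaying Solutions to a Semilinear Elliptic Equation and of CMC Surfaces in a Slab}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bounded positive solutions of
\[ \Delta u-u+u^p=0 \ \mbox{in} \ \R^N \]
that decay in only some directions. A solution that decays uniformly away from a line or a two-dimensional plane is shown to be rotationally symmetric about a parallel line or plane. This holds for all $N$, all $p>1$ and a general class of nonlinearities, and no periodicity is assumed. When $N\le 3$, the condition $u<1$ in one half-space already forces a plane of symmetry. We also prove the conjecture of Gui, Malchiodi and Xu, that only the ground state has zero Hamiltonian, in every dimension and for every subcritical $p$. On the geometric side, we prove that a connected, properly embedded surface of nonzero constant mean curvature in a slab of $\R^3$ has a plane of symmetry.
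\end{abstract}

\maketitle

\section{Introduction}

This paper is about classical solutions of
\begin{equation}\label{eq}
\Delta u-u+u^p=0 \ \mbox{in} \ \R^N,\qquad u>0,\quad u\in L^\infty(\R^N),
\end{equation}
where $N\ge2$ and $p>1$. We call $p$ subcritical if $(N-2)p<N+2$. In that range boundedness is automatic \cite{pqs}.

A solution that tends to zero at infinity is radial \cite{gnn}, and is therefore a translate of the ground state $Q$ \cite{bl,k}. Dancer \cite{d} found solutions that decay in $N-1$ variables and are periodic in the last one. Berestycki and Wei \cite{bw} obtained such solutions by minimizing the energy in a strip, and compared them with the Delaunay surfaces of constant mean curvature (CMC). These solutions also serve as the ends of the entire solutions built in \cite{dkpw,mal}.

Periodicity supplies the compactness that the moving plane method needs. We want to know what is true without it. Write $z=(x,y)\in\R^n\times\R^m=\R^N$, with $n\ge1$, and suppose only that
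\begin{equation}\label{decay}
\sup_{y\in\R^m}u(x,y)\to0 \quad\mbox{as } |x|\to\infty .
\end{equation}
When $m=1$, the Hamiltonian
\begin{equation}\label{ham}
H[u]=\int_{\R^{N-1}}\Big(\frac12|\nabla_xu|^2-\frac12u_y^2+\frac12u^2-\frac{u^{p+1}}{p+1}\Big)dx
\end{equation}
does not depend on $y$ \cite{gmx}. Three questions arise.

\smallskip
\noindent Q1: Does (\ref{decay}) force radial symmetry in $x$?

\noindent Q2: What if $u$ is known to be small on only one side of a hyperplane?

\noindent Q3: Is $H[u]>0$ unless $u$ is a translate of $Q$?
\smallskip

For $m=1$, Gui, Malchiodi and Xu \cite{gmx} proved symmetry under extra hypotheses, notably $H[u]\ne0$, which holds when $p$ is not subcritical. They conjectured that $H[u]=0$ only for translates of $Q$. Farina, Malchiodi and Rizzi \cite{fmr} obtained further cases of symmetry and of this conjecture under additional assumptions; see also \cite{bf}. Very recently Wei and Yang \cite{wy} classified the solutions of (\ref{eq})--(\ref{decay}) for $N=2$, $p=3$, which answers Q1 and Q3 in that case. We prove the following.

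\begin{theorem}\label{main}
Let $u$ be a solution of (\ref{eq}).

(1) If (\ref{decay}) holds with $m\le2$, then $u(x,y)=U(|x-x_0|,y)$ for some $x_0\in\R^n$, and $\partial_rU(r,y)<0$ for $r>0$.

(2) If $N\le3$ and $u<1$ in a half-space, then $u$ is symmetric about a hyperplane parallel to the boundary of that half-space. It decreases strictly with the distance from this hyperplane and tends to zero uniformly on both sides.

(3) If $p$ is subcritical and (\ref{decay}) holds with $m=1$, then $H[u]\ge0$. Equality holds if and only if $u$ is a translate of $Q$.
\end{theorem}

\noindent{\bf Remark:} Part (1) holds for $\Delta u+f(u)=0$ whenever
\begin{equation}\label{f}
f\in C^1([0,\infty)),\qquad f(0)=0,\qquad f'(0)<0 .
\end{equation}
For such $f$ the solutions need not be periodic in $y$ \cite{pv}. The general form of (2) is Theorem \ref{gen}. For the Allen--Cahn equation, where the conclusion is that $u$ is one-dimensional, a half-space theorem in dimensions $N\le3$ was proved in \cite{hlsww}.

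\smallskip
In CMC theory, the counterpart of (1) for $m=1$ is the theorem of Korevaar, Kusner and Solomon \cite{kks} that a properly embedded, cylindrically bounded CMC surface is rotational. The counterpart for $m=2$ asks whether a surface in a slab has a mirror plane. This question goes back to Meeks \cite{me}; see also Ros and Rosenberg \cite{rr} for surfaces in a half-space. We know of no earlier answer. Our method gives one with no assumption on topology, curvature or area.

\begin{theorem}\label{cmc}
Let $M\subset\R^3$ be a connected, properly embedded surface without boundary, of constant nonzero mean curvature. If $M$ lies between two parallel planes, then it is symmetric about a plane parallel to them, and each of its two open halves is a graph over a subset of that plane.

The same conclusion holds if $M$ lies in a half-space and its area in unit balls is uniformly bounded.
\end{theorem}

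The area hypothesis in the last statement holds when $M$ has bounded curvature \cite{mt}.

Both symmetry theorems come from one observation. Cut the superlevel sets of $u$, or the region enclosed by $M$, into parallel chords. The position of the midpoint of a chord is essentially the Alexandrov function of \cite{kks}, which is known to obey a maximum principle. That does not help when its supremum is approached only at infinity. We show that conservation of momentum gives the midpoint an elliptic equation in {\em divergence form}. A Liouville argument in the style of \cite{bcn,ac} then makes it constant. The computation can be viewed as a localized, infinitesimal form of Brock's continuous Steiner symmetrization \cite{br}.

For (3) we first extend the gradient estimate of Wei and Yang \cite[Theorem 3.1]{wy} to all $N$ and all subcritical $p$, following their proof. The new step is an identity that expresses $H[u]$ as an average of the defect in this estimate.

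The restriction $m\le2$ comes from the parabolicity of $\R^2$, and we do not treat $m\ge3$. Nor do we settle the conjecture of \cite{bw} that least energy solutions vary continuously with the width of the strip.

Parts (1) and (2) of Theorem \ref{main} are proved in Section 2, part (3) in Section 3, and Theorem \ref{cmc} in Section 4. Appendix A contains a local estimate used in Section 2. Appendix B contains two facts about $Q$ used in Section 3.

\section{Midpoints of chords: proof of (1) and (2) of Theorem \ref{main}}

Until further notice $z=(x,y)\in\R\times\R^{N-1}$. We set $F(s)=\int_0^sf$.

\begin{theorem}\label{gen}
Let $f$ satisfy (\ref{f}), and let $u\in C^2(\R^N)$ be a bounded positive solution of $\Delta u+f(u)=0$ with $\sup_yu(x,y)\to0$ as $x\to+\infty$. If $N\ge4$, assume also that
\begin{equation}\label{growth}
\int_{\{x>0,\ |y|<R\}}u^2=O(R^2\log R)\quad\mbox{as } R\to\infty .
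\end{equation}
Then either $u_x<0$ in $\R^N$, or $u$ is symmetric about a hyperplane $\{x=\lambda_0\}$ and $u_x<0$ for $x>\lambda_0$.
\end{theorem}

Since $f(u)/u$ is bounded, Harnack's inequality and interior estimates give
\begin{equation}\label{har}
|\nabla u|\le Cu .
\end{equation}
In particular (\ref{growth}) is invariant under translations. Choose $s_0,\kappa>0$ with $f'\le-\kappa^2$ on $[0,s_0]$, and $R_0$ with $u\le s_0$ for $x\ge R_0$. The maximum principle for bounded functions in a half-space yields
\begin{equation}\label{exp}
u\le s_0e^{-\kappa(x-R_0)}\quad\mbox{for } x\ge R_0 .
\end{equation}
Thus (\ref{growth}) also holds when $N\le3$.

We shall use the cut-off functions
\[ \eta_K(y)=\min\big\{1,\,(2-K^{-1}\log\log|y|)^+\big\}, \]
with $\eta_K=1$ for $|y|\le3$ and $K\ge1$. If a locally finite measure $\sigma$ on $\R^{N-1}$ satisfies
\begin{equation}\label{par}
\int_{\{3<|y|\le R\}}\frac{d\sigma}{|y|^2\log^2|y|}=O(\log\log R),
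\end{equation}
then $\int|\nabla\eta_K|^2d\sigma=O(1/K)$. A dyadic decomposition shows that (\ref{par}) holds if $\sigma(B_R)=O(R^2\log R)$.

Define the $C^1$ function
\[ \Phi(\lambda,t,y)=\frac12\int_{-1}^1u_x(\lambda+\tau t,y)\,d\tau . \]
It is even in $t$, and $2t\Phi=u(\lambda+t,y)-u(\lambda-t,y)$. For $\lambda\ge R_0$, the function $(u(x,y)-u(2\lambda-x,y))^+$ is bounded and subharmonic in $\{x>\lambda\}$ and vanishes on the boundary. Hence it is zero, and
\[ \lambda_0:=\inf\{\lambda:\ \Phi(\lambda',\cdot,\cdot)\le0\ \mbox{for all }\lambda'\ge\lambda\}\le R_0 . \]
Taking $t=0$ and applying the strong maximum principle, we get $u_x<0$ for $x>\lambda_0$. If $\lambda_0=-\infty$ we are done. Otherwise we translate so that $\lambda_0=0$, and put
\[ v=-u_x,\qquad w(x,y)=u(-x,y)-u(x,y). \]
Both functions are nonnegative in $\{x>0\}$. Each solves an equation $\Delta\phi+c(z)\phi=0$ in all of $\R^N$, with $c$ bounded. They are related by
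\begin{equation}\label{vw}
w_x(x,y)=v(x,y)+v(-x,y).
\end{equation}

We must show that $w\equiv0$. {\em Suppose that it is not.} By the strong maximum principle and Hopf's lemma,
\begin{equation}\label{neg}
\Phi(0,t,y)<0\quad\mbox{for all } (t,y).
\end{equation}
The next estimate is proved in Appendix A.

\begin{lemma}\label{local}
For each $R>0$ there is $C$ such that, for all $z=(t,y)$ with $t\ge0$,
\[ \|v\|_{C^{1,1/2}(B_R(z))}+\|w\|_{C^{1,1/2}(B_R(z))}\le C\,(v+w)(t+1,y). \]
\end{lemma}

It lets us go slightly beyond the critical plane, even in regions where $u$ is very small.

\begin{lemma}\label{trans}
There is $\delta\in(0,1)$ such that $\Phi_\lambda+|\Phi_t|<0$ at every zero of $\Phi$ with $-\delta\le\lambda\le0$.
\end{lemma}

\begin{proof}
Suppose the inequality fails at zeros $(\lambda_k,t_k,y_k)$ with $\lambda_k\le0$, $\lambda_k\to0$, $t_k\ge0$ and $t_k\to T\in[0,\infty]$. Let $z_k=(t_k,y_k)$ and $m_k=(v+w)(t_k+1,y_k)$. By Lemma \ref{local}, along a subsequence,
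\[ v(z_k+\cdot)/m_k\to V,\qquad w(z_k+\cdot)/m_k\to W\quad\mbox{in } C^1_{loc}(\R^N). \]
In $\{x>-T\}$ the limits are nonnegative weak supersolutions of $-\Delta+C$, and $(V+W)(1,0)=1$.

Suppose first that $T>0$. The equation $\Phi=0$ reads
\[ w(t_k-\lambda_k,y_k)=\int_{t_k+\lambda_k}^{t_k-\lambda_k}v(x,y_k)\,dx . \]
Hence $W(0)=0$. By the strong maximum principle, $W\equiv0$ and $V>0$ in $\{x>-T\}$. By (\ref{vw}),
\[ u_x(\lambda_k+t_k,y_k)/m_k\to-V(0),\qquad u_x(\lambda_k-t_k,y_k)/m_k\to V(0). \]
At a zero of $\Phi$, the difference of these two values of $u_x$ is $2t\Phi_\lambda$ and their sum is $2t\Phi_t$. So $2t_k(\Phi_\lambda+|\Phi_t|)/m_k\to-2V(0)<0$, a contradiction.

Suppose now that $T=0$. The integral formula for $\Phi$ gives
\[ \Phi/m_k\to-V(0),\qquad \Phi_\lambda/m_k\to-V_x(0),\qquad\Phi_t/m_k\to0 . \]
Thus $V(0)=0$. On $\{x=0\}$ we have $W=0$ and $W_x=2V$, so Hopf's lemma forces $W\equiv0$ in $\{x>0\}$. Then $V>0$ there, and Hopf's lemma gives $V_x(0)>0$. This is again a contradiction.
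\end{proof}

Let $\mathcal U=\{(t,y):\Phi(-\delta,t,y)>0\}$. By (\ref{neg}) and Lemma \ref{trans}, the function $\Phi(\cdot,t,y)$ has exactly one zero $\mu(t,y)$ in $(-\delta,0]$ if $(t,y)\in\mathcal U$, and none otherwise. The implicit function theorem gives $\mu\in C^1(\mathcal U)$ and $|\mu_t|<1$. Setting $\mu=-\delta$ outside $\mathcal U$ makes $\mu$ continuous on $\R^N$. By (\ref{neg}) and the definition of $\lambda_0$,
\begin{equation}\label{sup}
\mu<0\ \mbox{everywhere},\qquad\sup\mu=0 .
\end{equation}

On $\mathcal U^+=\mathcal U\cap\{t>0\}$ the points $z^\pm=(\mu\pm t,y)$ satisfy $u(z^+)=u(z^-)$. They are the ends of a chord with midpoint $\mu$. Put
\[ \alpha=-u_x(z^+),\qquad\beta=u_x(z^-),\qquad\xi^\pm=(\nabla_yu)(z^\pm). \]
Lemma \ref{trans} says that $|\beta-\alpha|<\alpha+\beta$, so $\alpha$ and $\beta$ are positive.

\begin{lemma}\label{key}
In the sense of distributions in $\mathcal U^+$,
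\begin{equation}\label{mid}
\partial_t(A\mu_t)+\dv_y(B\nabla_y\mu)=0,
\end{equation}
where $A=|\nabla u(z^+)-\nabla u(z^-)|^2$ and $B=4\alpha\beta$.
\end{lemma}

\begin{proof}
Differentiating $u(z^+)=u(z^-)$ gives
\begin{equation}\label{der}
(\alpha+\beta)\mu_t=\beta-\alpha,\qquad(\alpha+\beta)\nabla_y\mu=\xi^+-\xi^- .
\end{equation}
The momentum field
\[ (J^x,J^y)=\Big(\frac12u_x^2-\frac12|\nabla_yu|^2+F(u),\ u_x\nabla_yu\Big) \]
is divergence free. Hence, for any $C^1$ function $X(t,y)$, the field
\[ \big(J^x-\nabla_yX\cdot J^y,\ X_tJ^y\big),\qqu\mbox{with $J$ evaluated at }(X(t,y),y), \]
is divergence free in $(t,y)$. This is the chain rule for smooth $X$, and follows by approximation in general.

Take $X=\mu+t$ and $X=\mu-t$ and subtract the two fields. The terms $F(u)$ cancel. By (\ref{der}), the $t$-component of the difference is
\begin{multline*}
\frac{\alpha^2-\beta^2}2-\frac{|\xi^+|^2-|\xi^-|^2}2+\nabla_y\mu\cdot(\alpha\xi^++\beta\xi^-)\\
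=\frac{\alpha^2-\beta^2}2\,(1+|\nabla_y\mu|^2)=-\frac12A\mu_t .
\end{multline*}
For both choices of $X$ we have $X_tu_x=-2\alpha\beta/(\alpha+\beta)$. So the $y$-component of the difference is $-2\alpha\beta\nabla_y\mu=-\frac12B\nabla_y\mu$.
\end{proof}

\noindent{\bf Completion of proof of Theorem \ref{gen}:}
By (\ref{har}) and $u(z^+)=u(z^-)$,
\begin{equation}\label{AB}
0<B\le A\le Cu(t,y)^2\quad\mbox{in }\mathcal U^+ .
\end{equation}
Thus $A\to0$ as $t\to\infty$. Also $A\to0$ as $t\to0$, locally uniformly in $y$.

Let $\psi=(\mu+\delta/2)^+$. Let $\chi_j(t)$ be the piecewise linear cut-off that equals $1$ on $[1/j,j]$ and vanishes outside $[1/(2j),j+1]$. The function $\chi_j\eta_K^2\psi$ is Lipschitz and has compact support in $\mathcal U^+$. Testing (\ref{mid}) with it, and using Young's inequality and $|\mu_t|<1$, we get
\[ \int\chi_j\eta_K^2\Big(A\psi_t^2+\frac B2|\nabla_y\psi|^2\Big)\le2\int B\psi^2|\nabla\eta_K|^2+\int|\chi_j'|\,\eta_K^2A\psi , \]
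where all integrals are over $\mathcal U^+$. The last term tends to zero as $j\to\infty$. By (\ref{AB}), (\ref{growth}) and (\ref{par}), the other term on the right is $O(1/K)$.

Letting $K\to\infty$, we find that $\psi$ is constant on $\{t>0\}$. It is even in $t$ and continuous, so it is constant on $\R^N$. This contradicts (\ref{sup}). \qed

\medskip
\noindent{\bf Completion of proof of (1) of Theorem \ref{main}:}
Return to the splitting $\R^n\times\R^m$. Applying (\ref{exp}) in every direction of $\R^n$ gives $u\le Ce^{-\kappa|x|}$. For each unit vector $e\in\R^n$, the integral in (\ref{growth}) for the direction $e$ is therefore $O(R^m)$, and Theorem \ref{gen} applies. The monotone alternative is excluded by (\ref{decay}). So $u$ is symmetric about a hyperplane $\{x\cdot e=\lambda(e)\}$ and decreases strictly away from it. If $x_0$ is a maximum point of $u(\cdot,0)$, then $\lambda(e)=x_0\cdot e$ for every $e$, and (1) follows. \qed

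\medskip
\noindent{\bf Completion of proof of (2) of Theorem \ref{main}:}
Choose coordinates $(x,y)\in\R\times\R^{N-1}$ with $u<1$ for $x>0$. Let $\ell=\limsup_{x\to+\infty}\sup_yu$, and suppose that $\ell>0$. Translates $u(z_k+\cdot)$ along a suitable sequence with $x_k\to+\infty$ converge to a solution that attains its maximum $\ell$. Hence $\ell^p\ge\ell$, so $\ell=1$. Now
\[ \Delta(1-u)+\frac{u-u^p}{1-u}\,(1-u)=0\quad\mbox{for } x>0 . \]
By Harnack's inequality, $(1-u(z_k+\cdot))/(1-u(z_k))$ subconverges to a positive entire solution of $\Delta\phi+(p-1)\phi=0$. No such solution exists. Hence $\ell=0$, and Theorem \ref{gen} applies.

It remains to exclude $u_x<0$ in $\R^N$. In that case $-u_x$ is a positive solution of the linearized equation, so $\|\phi\|_{H^1}^2\ge p\int u^{p-1}\phi^2$ for all $\phi\in H^1(\R^N)$. For $\phi=ue^{-\epsilon|z|}$, equation (\ref{eq}) then gives
\[ \|\phi\|_{H^1}^2=\int u^{p-1}\phi^2+\epsilon^2\int\phi^2\le\Big(\frac1p+\epsilon^2\Big)\|\phi\|_{H^1}^2 , \]
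which is false for small $\epsilon$. \qed

\medskip
The following consequence parallels the description in \cite{hm} of the convex hulls of minimal surfaces.

\begin{corollary}
Let $u$ solve (\ref{eq}) in $\R^3$. The closed convex hull of $\{u\ge1\}$ is a ball, a solid round cylinder, a slab, or $\R^3$. In the first three cases $u$ is, respectively, radial, axially symmetric, or symmetric about the middle plane.
\end{corollary}

\begin{proof}
The vectors $e$ for which $e\cdot z$ is bounded above on $\{u\ge1\}$ form a convex cone $E$. By (2), $E$ is a linear subspace. If $E=\{0\}$, the hull is $\R^3$. Otherwise (2), applied to a basis of $E$, gives (\ref{decay}) with $\R^n=E$. By (1), the hull is the product of $E^\perp$ and a ball of $E$.
\end{proof}

\section{The sign of the Hamiltonian: proof of (3) of Theorem \ref{main}}

In this section $p$ is subcritical, $f(s)=s^p-s$, and
\[ \Sigma(s)=NF(s)-\frac{N-2}2sf(s)=\theta s^{p+1}-s^2,\qquad\theta=\frac N{p+1}-\frac{N-2}2\in(0,1). \]
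Recall that $Q'(r)<0$ for $r>0$, that $Q''(0)<0$, and that $Q'/Q\to-1$ as $r\to\infty$. Define $G$ by
\[ G(Q(r))=Q'(r)^2 . \]
Since $Q$ is a smooth function of $r^2$ with negative derivative, $G$ is smooth on $(0,Q(0)]$. We have $G'(Q)=2Q''$, and $G(s)/s^2\to1$ as $s\to0$. Extend $G$ smoothly so that $G<0$ on $(Q(0),\infty)$.

The next lemma is proved in Appendix B.

\begin{lemma}\label{Q}
(i) The function $\omega(r)=-Q'(r)/(rQ(r))$ is nonincreasing.

(ii) There is $\gamma\in C([0,Q(0)])\cap C^1((0,Q(0)))$ such that
\begin{equation}\label{gamma}
\gamma'>0,\qquad\gamma'G-\gamma f+\Sigma=0\quad\mbox{on } (0,Q(0)).
\end{equation}
\end{lemma}

For $N=2$ and $p=3$, the following estimate and its proof are due to Wei and Yang \cite{wy}.

\begin{lemma}\label{grad}
Every solution of (\ref{eq}) satisfies $|\nabla u|^2\le G(u)$, and hence $u\le Q(0)$. If $u$ takes the value $Q(0)$, or if $|\nabla u|^2=G(u)$ on a nonempty open set, then $u$ is a translate of $Q$.
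\end{lemma}

\begin{proof}
For $\lambda\ge1$, the function $Q_\lambda(r)=\lambda^{1/(p-1)}Q(\sqrt\lambda\,r)$ solves $\Delta Q_\lambda-\lambda Q_\lambda+Q_\lambda^p=0$. It satisfies $Q_\lambda'^2=G_\lambda(Q_\lambda)$, where
\[ G_\lambda(s)=\lambda^{\frac{p+1}{p-1}}G\big(\lambda^{-\frac1{p-1}}s\big). \]
Put $D_\lambda=|\nabla u|^2-G_\lambda(u)$. For large $\lambda$ we have $G_\lambda(u)\ge\lambda u^2/2$, so $D_\lambda\le0$ by (\ref{har}). Let $\Lambda$ be the least $\lambda\ge1$ for which $D_\lambda\le0$ in $\R^N$. Suppose that $\Lambda>1$, and choose $\lambda_k\uparrow\Lambda$ and points $z_k$ with $D_{\lambda_k}(z_k)>0$.

If $u(z_k)\to0$, then $u(z_k+\cdot)/u(z_k)$ subconverges to a positive entire solution of $\Delta\phi=\phi$ with $|\nabla\phi(0)|^2\ge\Lambda\phi(0)^2$. But every such solution has the form $\int_{S^{N-1}}e^{\xi\cdot z}d\sigma(\xi)$ with $\sigma\ge0$ \cite{cl}, so $|\nabla\phi|\le\phi$. This case is therefore impossible.

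After replacing $u$ by a limit of its translates, we may thus assume that $D=D_\Lambda$ attains its maximum $0$ at the origin. Write $q=Q_\Lambda$ and $u(0)=q(r)$. We have
\begin{equation}\label{boch}
\tfrac12\Delta D=|\nabla^2u|^2-\big(f'(u)+\tfrac12G_\Lambda''(u)\big)|\nabla u|^2-\tfrac12G_\Lambda'(u)\Delta u,
\end{equation}
and $\Delta u(0)=\Delta q(r)-(\Lambda-1)q(r)$.

If $r=0$, then $\nabla u(0)=0$ and $\Delta u(0)<Nq''(0)<0$. Hence
\[ \tfrac12\Delta D(0)\ge\tfrac1N\Delta u(0)\big(\Delta u(0)-Nq''(0)\big)>0 . \]

If $r>0$, then $\nabla D(0)=0$ says that $\nabla u(0)$ is an eigenvector of $\nabla^2u(0)$ with eigenvalue $q''(r)$. The other $N-1$ eigenvalues have sum $(N-1)q'/r-(\Lambda-1)q$. Subtract from (\ref{boch}) the corresponding identity for $q$, whose left side is zero. The Cauchy--Schwarz inequality gives
\[ \tfrac12\Delta D(0)\ge(\Lambda-1)\Big(qq''-q'^2-\frac{2qq'}r\Big)+\frac{(\Lambda-1)^2q^2}{N-1}. \]
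With $\tilde\omega=-q'/(rq)$, the expression in the large brackets is $q^2(\tilde\omega-r\tilde\omega')$. It is positive by Lemma \ref{Q}(i).

In both cases $\Delta D>0$ at a maximum point, which is impossible. Hence $\Lambda=1$.

The function $\rho=Q^{-1}(u)$ is therefore $1$-Lipschitz. If $u(z_0)=Q(0)$, then $u\ge Q(|\cdot-z_0|)$ with equality at $z_0$. The two solutions coincide by the strong maximum principle.

Finally, suppose that $u<Q(0)$ and that $|\nabla u|^2=G(u)$ in a ball. In this ball $|\nabla\rho|=1$ and $\Delta\rho=(N-1)/\rho$. Bochner's formula gives $|\nabla^2\rho|^2=(N-1)/\rho^2$. Since $\nabla^2\rho\,\nabla\rho=0$, this is the equality case of Cauchy--Schwarz, and so $\nabla^2(\rho^2/2)=I$. Thus $\rho=|z-z_0|$ in the ball for some $z_0$. By analyticity, $u=Q(|\cdot-z_0|)$ in $\R^N$.
\end{proof}

\noindent{\bf Completion of proof of (3) of Theorem \ref{main}:}
Now $x\in\R^{N-1}$ and $y\in\R$. Letting $y\to\infty$ in (\ref{ham}) shows that $H[Q]=0$. Let $u$ satisfy (\ref{decay}) and not be a translate of $Q$. Then $u<Q(0)$, and $u+|\nabla u|\le Ce^{-\kappa|x|}$. By Lemmas \ref{Q} and \ref{grad},
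\[ \mathcal D[u]:=\gamma'(u)\big(G(u)-|\nabla u|^2\big)\ge0,\qquad\mathcal D[u]\not\equiv0 . \]
Consider the vector field
\[ Z=\Big(x\cdot\nabla_xu+\frac{N-2}2u+\gamma(u)\Big)\nabla u-\Big(\frac12|\nabla u|^2-F(u)\Big)(x,0). \]
A direct computation gives
\[ \dv Z=\frac12|\nabla_xu|^2-\frac12u_y^2-F(u)+\Sigma(u)-\gamma(u)f(u)+\gamma'(u)|\nabla u|^2 . \]
The first three terms form the integrand of (\ref{ham}). By (\ref{gamma}), the last three add up to $-\mathcal D[u]$. Integrate over $\{|x|<R,\ y_1<y<y_2\}$ and let $R\to\infty$. We obtain
\begin{equation}\label{id}
\int_{y_1}^{y_2}\!\!\int_{\R^{N-1}}\mathcal D[u]\,dx\,dy=(y_2-y_1)H[u]+b_u(y_1)-b_u(y_2),
\end{equation}
where
\[ b_u(y)=\int_{\R^{N-1}}\Big(x\cdot\nabla_xu+\frac{N-2}2u+\gamma(u)\Big)u_y\,dx . \]
Since $b_u$ is bounded, (\ref{id}) implies $H[u]\ge0$.

Suppose that $H[u]=0$. Then $\mathcal D[u]\in L^1(\R^N)$, and $b_u$ is monotone with finite limits $b_\pm$ at $\pm\infty$. Let $\bar u$ be a $C^2_{loc}$ limit of $u(x,y+y_k)$ with $y_k\to+\infty$. By dominated convergence, $b_{\bar u}\equiv b_+$.

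Either $\bar u\equiv0$, or $\bar u$ is a positive solution with $\mathcal D[\bar u]=0$ on the nonempty open set $\{\bar u<Q(0)\}$. In the second case $\bar u$ is a translate of $Q$, by Lemma \ref{grad}. In either case $b_{\bar u}(y)\to0$ as $y\to\infty$, so $b_+=0$. In the same way $b_-=0$. Now (\ref{id}) gives $\mathcal D[u]\equiv0$, a contradiction. \qed

\section{CMC surfaces: proof of Theorem \ref{cmc}}

Write points of $\R^3$ as $(x,y)\in\R\times\R^2$, call the $x$-direction vertical, and assume $M\subset\{x\le0\}$. The surface $M$ is real analytic and divides $\R^3$ into two components. Let $\Omega$ be the one whose outer unit normal $\nu=(\nu^x,\nu')$ satisfies $\dv_M\nu=h>0$.

The domain $\Omega$ contains no ball of radius greater than $2/h$, as one sees by moving such a ball until it first touches $M$. Hence $\Omega$ lies in every closed half-space that contains $M$.

Each vertical line meets $M$ in a discrete set, since otherwise analyticity would put the whole line in $M$. In particular $\nu^x$ does not vanish on any open subset of $M$.

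We have no curvature bound, and so no analogue of Lemma \ref{trans}. Instead we work with all chords at once and keep track of how they merge.

\subsection{The chord inequality}

A {\em chord} over $y$ is a bounded component $(a,b)$ of $\{x:(x,y)\in\Omega\}$. To each chord we attach
\[ \mu=\frac{a+b}2,\qquad d=\nu'(b,y)-\nu'(a,y)\in\R^2 . \]
Fix $c<0$, let $\varphi(s)=((s-c)^+)^2$, and define
\[ S(y)=\sum\varphi(\mu)\,d, \]
where the sum is over the chords over $y$. A chord with $\mu>c$ has $a>2c$, so only finitely many terms are nonzero.

\begin{lemma}\label{chord}
In the sense of distributions in $\R^2$,
\[ \dv S\le-\frac12\sum\varphi'(\mu)|d|^2 . \]
\end{lemma}

\begin{proof}
Let $\mathcal Z=M\cap\{\nu^x=0\}\cap\{x\ge2c-1\}$, and let $\Gamma$ be its projection to $\R^2$. The projection is proper on $M\cap\{x\ge2c-1\}$. So $\mathcal Z$ and $\Gamma$ are closed subanalytic sets of dimension at most one. We use two standard facts \cite{bm}. Each of these sets is an embedded analytic curve outside a locally finite set of points. Also, the number of points of $M\cap\{x\ge2c-1\}$ over $y$ is locally bounded. In particular $S$ is locally bounded.

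{\em Step 1: away from $\Gamma$.} Here the ends of the contributing chords are locally analytic functions $a(y)$, $b(y)$, and $S$ is $C^1$. Put $W_a=\sqrt{1+|\nabla a|^2}$ and $W_b=\sqrt{1+|\nabla b|^2}$. These are the area elements of the two graphs. Locally $|\nabla S|\le C\sum_{\mu>c}(W_a+W_b)$, so $\nabla S$ is integrable on bounded subsets of $\R^2\setminus\Gamma$.

On each graph the mean curvature equation reads $\dv_y\nu'=h$. Hence $\dv d=0$, and
\[ \dv S=\sum\varphi'(\mu)\nabla\mu\cdot d . \]
The normal at the upper end is $n_b=(1,-\nabla b)/W_b$. The mirror image of the normal at the lower end is $n_a=(1,\nabla a)/W_a$. The horizontal part of $n_b-n_a$ is $d$, and $W_bn_b-W_an_a=(0,-2\nabla\mu)$. As in the uniqueness theory for minimal graphs \cite{ck},
\[ -2\nabla\mu\cdot d=(W_bn_b-W_an_a)\cdot(n_b-n_a)=\frac{W_a+W_b}2\,|n_b-n_a|^2\ge|d|^2 . \]
This proves the inequality in $\R^2\setminus\Gamma$.

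{\em Step 2: across $\Gamma$.} Let $y_0$ be a smooth point of $\Gamma$, with unit normal $e$. The singular points of $\mathcal Z$, and the points where $\mathcal Z$ has a vertical tangent, project to a set of length zero. Discard this set. At each point of $\mathcal Z$ over $y_0$, the tangent plane of $M$ is then vertical and projects onto the tangent line of $\Gamma$. So $\nu'=\pm e$ at these points.

Let $S^\pm=\lim_{s\to0^\pm}S(y_0+se)$. We claim that these limits exist and that
\begin{equation}\label{jump}
S^+\cdot e\le S(y_0)\cdot e\le S^-\cdot e .
\end{equation}
Consider the vertical plane over the line $y_0+se$, with coordinates $(s,x)$. Near a point $(x_*,y_0)\in\mathcal Z$ it cuts $M$ in a curve $s=\vartheta(x-x_*)^j+\cdots$, with $\vartheta\ne0$ and $j\ge2$. There are three possibilities.
\begin{itemize}
\item The integer $j$ is odd. Then $x_*$ is an end point that moves continuously with $s$, just as at a point of $M\setminus\mathcal Z$.
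\item The integer $j$ is even, and the vertical line lies outside $\Omega$ near $x_*$. Then a short chord appears on one side of $\Gamma$. Its contribution to $S$ tends to zero as $s\to0$.
\item The integer $j$ is even, and $x_*$ is the common end of two components $(a,x_*)$ and $(x_*,b)$ over $y_0$. These stay separate on the side of $\Gamma$ towards which $\nu'(x_*,y_0)$ points. They merge on the other side.
\end{itemize}
Put $g(x)=\nu'(x,y_0)\cdot e$, so that $|g|\le1$. Then $S^-$ is obtained from $S(y_0)$ by successive mergers at points where $g=1$, and $S^+$ by mergers at points where $g=-1$.

Let $\varphi_1\ge\varphi_0\ge\varphi_2$ be the values of $\varphi$ at the midpoints of $(x_*,b)$, $(a,b)$ and $(a,x_*)$. One merger changes $S\cdot e$ by
\begin{multline*}
\varphi_0\big(g(b)-g(a)\big)-\varphi_1\big(g(b)-g(x_*)\big)-\varphi_2\big(g(x_*)-g(a)\big)\\
=(\varphi_1-\varphi_0)\big(g(x_*)-g(b)\big)+(\varphi_0-\varphi_2)\big(g(x_*)-g(a)\big).
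\end{multline*}
If $-\infty\le a\le2c$, then $\varphi_0=\varphi_2=0$ and the terms containing $g(a)$ are absent. Mergers below height $2c$ have no effect. The change is nonnegative when $g(x_*)=1$ and nonpositive when $g(x_*)=-1$. This proves (\ref{jump}).

Near a smooth point of $\Gamma$, the distributional divergence of $S$ is its pointwise divergence plus $(S^+-S^-)\cdot e$ times arclength on $\Gamma$. By Steps 1 and 2, the inequality holds outside a locally finite set of points. Since $S$ is locally bounded, cutting off small discs around these points extends it to $\R^2$.
\end{proof}

\subsection{Area growth in a slab}

We adapt the universal superharmonic functions used for minimal surfaces in \cite{ckmr}.

\begin{lemma}\label{area}
If $M$ lies in a horizontal slab, then the projection to $\R^2$ of its area measure satisfies (\ref{par}).
\end{lemma}

\begin{proof}
Write $r=|y|$. Let $\zeta$ be a smooth function on the closed slab such that
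\[ \zeta=\log\log r-\frac{x^2}{r^2\log r}\quad\mbox{for } r\ge3 . \]
The Hessian of $\log\log r$ in $\R^2$ has trace $-1/(r^2\log^2r)$. For $r\ge3$ its eigenvalues are at least $-2/(r^2\log r)$. The Hessian of the second term has $xx$-entry $-2/(r^2\log r)$, and its other entries are $O(r^{-3})$. Since $1-(\nu^x)^2=|\nu'|^2$, for large $r$ we get
\begin{align*}
\dv_M\nabla\zeta&=\Delta\zeta-\nabla^2\zeta(\nu,\nu)\\
&\le-\frac1{r^2\log^2r}+\frac{2|\nu'|^2}{r^2\log r}-\frac{2|\nu'|^2}{r^2\log r}+O(r^{-3})\le-\frac1{2r^2\log^2r}.
\end{align*}

Let $K=\log\log R$. Choose a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,K]$, $\chi=0$ on $[K+1,\infty)$ and $|\chi'|\le2$. The field $X=-\chi(\zeta)\nabla\zeta$ has compact support in the closed slab, which contains $\Omega$. Therefore
\[ \int_M\dv_MX=h\int_MX\cdot\nu=h\int_\Omega\dv X . \]
On the left, $\dv_MX\ge-\chi(\zeta)\dv_M\nabla\zeta$. On the right, $|\dv X|\le C/(r^2\log r)$ for $r\ge3$, and $X=0$ where $\log\log r\ge K+C$. The right side is thus $O(K)$. Any fixed compact part of $M$ contributes $O(1)$, and so
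\[ \int_{M\cap\{3<r\le R\}}\frac{dA}{r^2\log^2r}=O(K).\qedhere \]
\end{proof}

\subsection{Completion of proof of Theorem \ref{cmc}}

Test Lemma \ref{chord} with $\eta_K^2$. Since $\varphi^2\le\frac12|c|^3\varphi'$ on $(-\infty,0]$, the Cauchy--Schwarz inequality gives
\begin{align*}
\int_{\R^2}\eta_K^2\sum\varphi'(\mu)|d|^2\,dy&\le8|c|^3\int_{\R^2}|\nabla\eta_K|^2\,\#\{\mbox{chords with }\mu>c\}\,dy\\
&\le8|c|^3\int_{M\cap\{x>2c\}}|\nabla\eta_K|^2\,dA .
\end{align*}
The right side tends to zero as $K\to\infty$. In the slab case this follows from Lemma \ref{area}. In the half-space case it follows because $M\cap\{x>2c,\ |y|<R\}$ has area $O(R^2)$. Since $c$ is arbitrary, $d=0$ for all chords over almost every $y$.

Call a chord transversal if $\nu^x\ne0$ at both of its ends. Near such a chord $d\equiv0$ by continuity. So $\nabla b=-\nabla a$ there, and $\mu$ equals a constant $\mu_0$. The reflection in $\{x=\mu_0\}$ then maps an open piece of $M$ into $M$. By analyticity and connectedness it maps $M$ onto itself.

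Transversal chords exist. By Sard's theorem, almost every vertical line is transversal to $M$, which settles the slab case. In the half-space case it is enough that $\nu^x<0$ somewhere. If not, the Jacobi field $\nu^x$ would be positive. Then $M$ would be complete, noncompact and stable, and such a CMC surface in $\R^3$ is a plane \cite{si}. This is excluded by $h>0$.

So $M$ is symmetric about a plane $\{x=\mu_0\}$, and both $M$ and $\Omega$ lie in a slab. There is only one such plane, since two would make $M$ invariant under a vertical translation. Hence every transversal chord has midpoint $\mu_0$. It follows that $\nu^x\ge0$ on $M\cap\{x>\mu_0\}$, and the strong maximum principle for the Jacobi equation gives $\nu^x>0$ there. A vertical line going upwards can therefore only leave $\Omega$ above height $\mu_0$, so it meets this half of $M$ at most once. \qed

\section*{Appendix A: Proof of Lemma \ref{local}}

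Let $m_0=(v+w)(t+1,y)$. Constants may depend on $R$ but not on $z$.

A point $(x,y')\in B_{R+4}(z)$ with $x>0$ can be joined to $(t+1,y)$ by a Harnack chain in $\{x>0\}$ consisting of at most $C(1+\log^+(1/x))$ balls of radius at most $1$. Hence, for some $\tau>0$,
\[ v+w\le Cm_0(1+x^{-\tau})\quad\mbox{in } B_{R+4}(z)\cap\{x>0\}. \]
Because $t\ge0$, reflection in $\{x=0\}$ maps the part $\{x<0\}$ of any ball centred at $z$ into that ball. Since $w$ is odd, $|w|\le Cm_0(1+|x|^{-\tau})$ in all of $B_{R+4}(z)$.

The local maximum principle \cite[Theorem 9.20]{gt} bounds a solution on a smaller ball by its $L^\epsilon$ quasinorm on a larger one, for any $\epsilon>0$. Choosing $\epsilon\tau<1$, we get $|w|\le Cm_0$ in $B_{R+3}(z)$. Interior $W^{2,q}$ estimates then give $\|w\|_{C^{1,1/2}(B_{R+2}(z))}\le Cm_0$.

By (\ref{vw}), it follows that $|v|\le Cm_0(1+|x|^{-\tau})$ in all of $B_{R+2}(z)$. The same two estimates give $\|v\|_{C^{1,1/2}(B_R(z))}\le Cm_0$. \qed

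\section*{Appendix B: Proof of Lemma \ref{Q}}

(i) We follow \cite[Lemma 3.2]{wy}. The function $\omega$ is smooth, even and positive, and it tends to zero at infinity. It solves $r\omega'=r^2\omega^2-N\omega-1+Q^{p-1}$. Differentiating, we get
\[ r\omega''+(N+1-2r^2\omega)\omega'=r\omega E,\qquad E=2\omega-(p-1)Q^{p-1}. \]
So $\omega''$ has the sign of $E$ at every critical point of $\omega$, including $r=0$.

Suppose that $(r_1,r_2)$ is a maximal interval in $(0,\infty)$ on which $\omega'>0$. Then $r_2<\infty$ and $E(r_1)\ge0\ge E(r_2)$. But $E$ is strictly increasing on this interval, a contradiction.

(ii) Put
\[ I(r)=\int_0^r\Sigma(Q(s))s^{N-1}ds,\qquad J(r)=\int_0^rf(Q(s))s^{N-1}ds=-r^{N-1}Q'(r). \]
Then $J>0$ on $(0,\infty)$ and $J(\infty)=0$. Pohozaev's identity gives $I(\infty)=0$. The function $\Sigma$ changes sign only at $s_1=\theta^{-1/(p-1)}>1$, so $I>0$ on $(0,\infty)$. The quotient
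\[ k(s)=\frac{\Sigma(s)}{f(s)}=s\Big(\theta-\frac{1-\theta}{s^{p-1}-1}\Big) \]
is positive and strictly increasing on $(0,1)$ and on $(s_1,\infty)$.

We claim that $\Sigma(Q)J<f(Q)I$ for all $r>0$.
\begin{itemize}
\item If $Q(r)>s_1$, then $I(r)>k(Q(r))J(r)$. Multiply by $f(Q(r))>0$.
\item If $1\le Q(r)\le s_1$, then $\Sigma(Q(r))\le0\le f(Q(r))$, and the two do not both vanish.
\item If $Q(r)<1$, then $I(r)=\int_r^\infty k(Q)|f(Q)|s^{N-1}ds<k(Q(r))J(r)$. Multiply by $f(Q(r))<0$.
\end{itemize}

Thus $I/J$ is positive and has negative derivative. It tends to $k(Q(0))$ as $r\to0$. Define $\gamma(Q(r))=I(r)/J(r)$. Then $\gamma'>0$, and $\gamma$ extends continuously to $[0,Q(0)]$. Differentiating $r^{N-1}\gamma(Q)Q'=-I$ gives (\ref{gamma}). \qed

\end{document}
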